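\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\double}{\mathfrak{D}}

\begin{document}
\title{RAAGedy right-angled Coxeter groups in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the finite simple graphs that present a right-angled Coxeter group quasiisometric to some right-angled Artin group. There is no restriction on the dimension. The characterization consists of a separation property of the graph, a comparison between a graph of parabolic subgroups and an extension graph, and an integrality condition on densities.

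These conditions can be checked by an algorithm, which produces a right-angled Artin group in the quasiisometry class whenever there is one.
\end{abstract}
\maketitle

\section{Introduction}

Each right-angled Artin group (RAAG) is commensurable to a right-angled Coxeter group (RACG) \cite{DJ}, but RACGs are much more varied than RAAGs. Cashen, Dani, Edletzberger, and Karrer \cite{CDEK} call a finite simple graph $\Gamma$ \emph{RAAGedy} when its RACG $W_\Gamma$ is quasiisometric to a RAAG, and they pose the following problem.

\begin{question}[{\cite[Question~1.1]{CDEK}}]\label{q}
For which graphs $\Gamma$ is $W_\Gamma$ quasiisometric to a RAAG?
\end{question}

For triangle-free graphs they find several sufficient conditions and several obstructions. Together these decide all cases with at most 10 vertices, and leave 8 graphs with 11 vertices undecided. We answer Question~\ref{q} for all finite graphs.

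\subsection{Background}
Sufficient conditions are given in \cite{DJ,DL,CDEK}. Complete answers are known for planar triangle-free graphs \cite{NT}, and for triangle-free graphs when the RAAG is required to be defined by a tree \cite{Cas}. Obstructions come from divergence \cite{DT}, from Morse subgroups and Morse boundaries \cite{Beh,CKR}, and from splittings over subgroups of products \cite{Mu}. The finer obstructions of \cite{CDEK} rest on a theorem of Oh \cite{Oh} about square complexes, which ties them to dimension 2.

\subsection{Summary of the main results}
For a set $T$ of vertices of a graph, let $\lk(T)$ be the set of their common neighbors, let $\partial T$ be the set of vertices outside $T$ with a neighbor in $T$, and let $T^\circ$ be $T$ without its cone vertices.

\begin{definition}
A set $S\subset\Gamma$ is \emph{loose} if $\lk(S^\circ)$ is not a clique. The graph $\Gamma$ is \emph{loosely separated} if any two nonadjacent vertices lie in different components of $\Gamma-S$ for some loose $S$.
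\end{definition}

\begin{definition}
A nonempty set $L\subset\Gamma$ is \emph{closed} if it is not a join and $L=\lk(\lk(L)^\circ)^\circ$. It is \emph{active} if, moreover, two of its vertices are separated in $\Gamma$ by a set $S$ with $S^\circ\subset\lk(L)$. We use the same words for conjugates of $W_L$.

The \emph{graph of lines} $\E=\E(\Gamma)$ has one vertex for each 2--ended active subgroup, called a \emph{rigid line}. For each other active subgroup it has vertices indexed by $\Z$, called \emph{free lines}. Two lines are adjacent when their subgroups commute. The group $W_\Gamma$ acts by conjugation, keeping indices.
\end{definition}

We compare $\E$ with the extension graph $\Delta^e$ of a RAAG $A_\Delta$, the commutation graph of the conjugates of the generators \cite{KK}. In any graph, a \emph{sector} is a component $U$ of the complement of the star of a vertex. Sectors with the same boundary are \emph{parallel}. A sector is \emph{flat} if $K(U):=\lk(\partial U)$ is a clique. Two flat sectors $U$ and $V$ \emph{face} each other if $K(U)$ meets $V$ and $K(V)$ meets $U$.

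Sectors of the finite graph $\Delta$ are called \emph{blocks}. Each sector of $\Delta^e$ is labelled by a block (Lemma~\ref{ext}). If $\Gamma$ is loosely separated then a flat sector $U$ of $\E$ has a position in a flat $\Z^{K(U)}$ of the Davis complex. A periodic family of parallel flat sectors thus has a \emph{density}, its average number of members per vertex (Section~\ref{sec:sectors}).

\begin{theorem}\label{main}
A finite simple graph $\Gamma$ is RAAGedy if and only if the following hold.
\begin{enumerate}
\item[(LS)] $\Gamma$ is loosely separated.
\item[(EG)] There are a finite graph $\Delta$ and an isomorphism $\E(\Gamma)\to\Delta^e$ under which parallel sectors in the same $W_\Gamma$--orbit have the same label.
\item[(D)] For some such isomorphism there are a positive function $\lambda$ on the rigid lines, taking finitely many values, and positive integers $\mu(C)$, one for each flat block $C$, such that:
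\begin{itemize}
\item for each flat sector $U$, with label $C$, the sectors parallel to $U$ with label $C$ have density $\mu(C)\prod_{\ell\in K(U)}\lambda(\ell)$;
\item no two blocks with $\mu>1$ face each other.
\end{itemize}
\end{enumerate}
In that case $W_\Gamma$ is quasiisometric to the RAAG whose graph is obtained from $\Delta$ by repeating each flat block $C$ exactly $\mu(C)$ times, starting with the smallest blocks.
\end{theorem}

Conditions (EG) and (D) concern an infinite graph, but they reduce to a finite check.

\begin{theorem}\label{algo}
There is an algorithm that decides whether a finite simple graph $\Gamma$ is RAAGedy and, if it is, outputs a graph whose RAAG is quasiisometric to $W_\Gamma$.
\end{theorem}

Section~\ref{sec:ls} shows that (LS) is necessary. Section~\ref{sec:lines} relates $\E$ to the Davis complex, and Section~\ref{sec:recog} gives a local criterion for $\E$ to be an extension graph. The two directions of Theorem~\ref{main} are proved in Sections~\ref{sec:suff} and~\ref{sec:nec}, and Theorem~\ref{algo} in Section~\ref{sec:algo}.

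\subsection{Comparison to work on RAAGs}
Several ideas come from the study of quasiisometries between two RAAGs. Huang \cite{HuaI,HuaII} uses the extension graph as an invariant. Under restrictions on the outer automorphism group, he builds a new RAAG by cubulating partitions of the sectors at each vertex, and Section~\ref{sec:recog} follows that idea. Merging interchangeable sectors is in the spirit of bisimilarity \cite{BN}, and densities are relatives of the stretch factors of \cite{CM,Mar}. Here no RAAG is given in advance, none is excluded, and $\E$ need not be an extension graph at all.

\section{Preliminaries}

\subsection{Graphs}
Sets of vertices are identified with induced subgraphs. The empty set is a clique, and its link is the whole graph. A component $U$ of the complement of $\omega$ is \emph{full} if $\partial U=\omega$. Every component that meets $\lk(\omega)$ is full. A \emph{separator} is a set $\omega$ with $\lk(\omega)\ne\emptyset$ and at least two full components. Sectors are exactly the full components of separators $\omega$ that do not contain all of $\lk(\omega)$.

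For distinct nonadjacent vertices $\ell$ and $m$, let $U(\ell,m)$ be the component of the complement of $\st(\ell)$ containing $m$. The \emph{sectors of} a set $T$ are the $U(\ell,m)$ with $\ell,m\in T$. The \emph{separators of} $T$ are those having two full components that meet $T$.

\subsection{The Davis complex}
We assume that $W=W_\Gamma$ is infinite, and identify it with the vertex set of its Davis complex, of dimension $\delta$, with the word metric. A set $T\subset\Gamma$ is \emph{essential} if $T=T^\circ$. It is then a join of irreducible sets, its \emph{factors}. A \emph{standard coset} is a set $gW_T$, and its \emph{group} is the parabolic subgroup $gW_Tg^{-1}$. Adjectives pass from $T$ to these cosets and groups. We often translate a given vertex to $1$, so that the standard cosets through it become special subgroups. We use the following standard facts; see \cite{Dav} and \cite[Section~2]{CDEK}.

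\begin{enumerate}[(F1)]
\item Standard cosets are convex. If $Y$ is convex, with gate projection $\pi_Y$, then a wall crosses $\pi_Y(Z)$ if and only if it crosses $Y$ and $Z$. If $Z$ is convex and meets $Y$ then $\pi_Y(Z)\subset Z$. The $r$--neighborhood of $Y$ lies in a convex subset of its $\delta r$--neighborhood. Finitely many pairwise intersecting convex sets have a common vertex.
\item Intersections of parabolic subgroups are parabolic, and they represent the coarse intersections of the corresponding cosets. If $T$ is essential then $W_T$ has centralizer $W_{\lk(T)}$ and normalizer $W_T\times W_{\lk(T)}$. We have $gW_Sg^{-1}\le W_T$ if and only if $S\subset T$ and $g\in W_TW_{\lk(S)}$.
\item Let $Z$ be connected and let $P$ be a standard coset. If the reflection in each wall crossing both of them preserves $Z$, then $\pi_P(Z)$ is a standard coset whose group preserves $Z$. Indeed, $\pi_P(Z)$ is connected and is preserved by the reflection in each of its edges.
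\item The components of $W-W_S$ correspond to pairs consisting of a component $C$ of $\Gamma-S$ and a coset of $W_{\partial C}$ in $W_S$. That coset is the \emph{frontier} of the component, which is entered from it along edges labelled in $C$.
\end{enumerate}

A \emph{cut} is a standard coset $H$ together with a component $\Omega$ of $W-H$ whose frontier is $H$. Its \emph{sides} are $\Omega$ and $W-(H\cup\Omega)$. The union of a side with $H$ is a \emph{closed side}, and is convex. If $H=W_S$ and $\Omega$ corresponds to $C$, then $W_T$ meets $\Omega$ exactly when $T$ meets $C$, and meets the other side exactly when $T\not\subset S\cup C$.

If $T$ is essential and irreducible then its \emph{closure} $\lk(\lk(T)^\circ)^\circ$ is a closed set containing $T$. If $F$ is essential then the factors of $\lk(F)^\circ$ are closed. The \emph{region} of a closed subgroup $gW_Lg^{-1}$ is $gW_{L\cup\lk(L)}$, and its \emph{fibers} are the cosets of $W_{\lk(L)}$ in the region.

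\begin{lemma}\label{active}
Let $\Gamma$ be loosely separated. Then closed pairs are active, and $\lk(S^\circ)$ contains an active set for every loose $S$. In particular, every closed set contains an active set.
\end{lemma}
\begin{proof}
Let $F\supset S^\circ$ be maximal among essential loose sets. Two nonadjacent vertices of $\lk(F)$ are separated by a loose set. This set contains $F$, so its essential part is $F$. The factor of $\lk(F)^\circ$ containing the two vertices is therefore active. For the other claims take $S=\lk(L)$ with $L$ closed.
\end{proof}

\subsection{Extension graphs}
The \emph{double} $\double(\Delta)$ replaces each vertex of $\Delta$ by two nonadjacent twins. It is loosely separated. Its Davis complex is isomorphic to the universal cover of the Salvetti complex of $A_\Delta$, with cosets of $W_{\double(T)}$ corresponding to cosets of $A_T$ \cite{DJ}.

\begin{lemma}\label{ext}
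Let $C$ be a block of $\Delta$, and let $F=\partial C$ and $E=\lk(F)$.
\begin{enumerate}
\item $\Delta^e$ consists of the translates of $(C\cup F)^e$, the \emph{inner parts}, and the translates of $(\Delta-C)^e$, the \emph{outer parts}, glued in the pattern of a tree along the translates of $F^e$. The star of a vertex not labelled in $F$ lies in one part.
\item $C$ lies in a sector $U_C$ with boundary $F^e$. The translates of $U_C$ parallel to it form an $A_E$--orbit. They correspond bijectively to the inner parts containing $F^e$, and to the cosets of $A_{C\cap E}$ in $A_E$.
\item Every sector of $\Delta^e$ is a translate of $U_{C'}$ for a unique block $C'$, its \emph{label}.
\item An automorphism of $\Delta^e$ that is a translation on each part preserves labels.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) and (2), take the Bass--Serre tree of $A_{C\cup F}*_{A_F}A_{\Delta-C}$ and group together edges with equal stabilizers. This also gives uniqueness in (3).

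For existence, write the sector as $U=U(\ell,m)$ with the star cosets of $\ell$ and $m$ as close as possible. If they meet, we are done. Otherwise the first edge of a shortest path from the coset of $m$ to that of $\ell$ determines a vertex $n$ of $\Delta^e$ whose link separates $\ell$ from $m$. Then $U=U(\ell,n)$ if $n\in U$, and $U=U(n,m)$ if not. Both contradict minimality.

For (4), consider a sector with label $C'$. If $\partial C'\subset F$ then some part contains its boundary and one of its vertices. Otherwise it is $U(\ell,m)$ for $\ell$ and $m$ in the star of a vertex labelled in $\partial C'-F$.
\end{proof}

\subsection{Coarse geometry}
We quote four theorems. The first is due to Huang \cite[Section~3]{HuaI}; see also \cite[Section~5]{AGM}. For disconnected $\Delta$ one combines it with the invariance of 1--ended free factors \cite{PW}.

\begin{theorem}\label{huang}
A self-quasiisometry of $A_\Delta$ sends each coset of a maximal join subgroup to within Hausdorff distance $R$ of another, where $R$ depends only on $\Delta$ and the quasiisometry constants.
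\end{theorem}

\begin{theorem}[{\cite[Section~4]{CF}}]\label{cf}
Every subgroup of $W$ has an element whose parabolic closure has finite index in that of the subgroup. An infinite order element that does not lie in a product of two infinite commuting parabolic subgroups has rank one, so is Morse.
\end{theorem}

\begin{theorem}[\cite{KKL}]\label{kkl}
A quasiisometry between RACGs induces a bijection between the factors that are not 2--ended, and quasiisometries between corresponding factors that commute with the projections up to uniformly bounded error. Hence it sends cosets of the product of the 2--ended factors uniformly close to such cosets.
\end{theorem}

The theorem of \cite{KKL} applies here because the factors contain rank one elements, by Theorem~\ref{cf}.

\begin{theorem}[\cite{Why}]\label{whyte}
A quasiisometry between uniformly discrete, nonamenable spaces of bounded geometry is at bounded distance from a bijection. The bound depends only on the constants in the hypotheses.
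\end{theorem}

The next lemma is a colored version of a construction of Papasoglu and Whyte \cite{PW}. We use that uniform quasiisometries between the vertex spaces of two trees of spaces, respecting the attaching points, combine to a quasiisometry.

\begin{lemma}\label{pw}
Let $G=G_1*\dots*G_r*\F$ and $H=H_1*\dots*H_n*\F_2$ be finitely generated, with $\F$ free of rank at least 2 and with trivial factors allowed. Assign each $i$ a color $c(i)\in\{1,\dots,n\}$, using every color. Suppose we are given uniform quasiisometries from each coset $gG_i$ to $H_{c(i)}$. Then there is a quasiisometry $G\to H$ that matches the cosets of color $j$ bijectively with the cosets of $H_j$, and on each coset is uniformly close to a translate of the given map. Its constants depend only on the groups and the given constants.
\end{lemma}
\begin{proof}
The case $n=0$ is clear. View $G$ as made of the cosets $gG_i$ and of Cayley trees of $\F$. Color the vertices of $\F_{nk}$ by a homomorphism to $\Z/n$ sending $k$ generators to each residue. Replace each tree by the Cayley tree of $\F_{nk}$, using Theorem~\ref{whyte} to match the attached cosets of color $j$ with the vertices of color $j$. Now each vertex lies in one coset, and has $2k$ tree edges leading to each color.

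Replace each coset by $H_{c(i)}$ using the given map. If $k$ is large, we can move the ends of the tree edges boundedly within each copy of $H_j$ so that every vertex has at least three, and boundedly many, tree edges leading to each color. The tree edges now form trees of bounded valence in which every color is dense. These are uniformly quasiisometric to $\F_2$. Replace each by $\F_2$, using Theorem~\ref{whyte} to match each color with the whole vertex set. The result is the Cayley graph of $H$.
\end{proof}

\section{Loose separation}\label{sec:ls}

\subsection{Coarse separation is visible}
The first lemma is a coarse relative of the visual decomposition theorem \cite{MT}.

\begin{lemma}\label{visual}
Let $P$ be a standard coset, and consider two infinite edge paths whose distance from $P$ tends to infinity. If a finite neighborhood of $P$ separates their tails, then so does a cut that is coarsely contained in $P$.
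\end{lemma}
\begin{proof}
Let $P=W_T$ and $c\notin T$. Collapsing the edges labelled $c$ gives the Cayley graph of an index 2 reflection subgroup $W_{\Gamma_c}$. Here $\Gamma_c$ is the link double, consisting of two copies $\Gamma_0,\Gamma_1$ of $\Gamma-\{c\}$ glued along $\lk(c)$, whose vertices stand for $s$ and $csc$. The subgroup $W_T$ is still special. Collapsing does not increase distances. It decreases the distance from $W_Tx$ to $W_T$ if $x$ is shortest in $W_Tx$ and begins with $c$. A neighborhood of $W_T$ consists of finitely many cosets $W_Tx$, so after finitely many collapses $W_T$ itself separates the tails.

By (F4), it remains to show that if a standard coset of $W_{\Gamma_c}$ coarsely contained in $P$ separates the tails, then so does one of $W$. Take the coset minimal and translate it to $W_S$, with $S\subset\Gamma_c$. The tails then correspond to distinct full components $C,C'$ of $\Gamma_c-S$.

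Suppose $S$ meets both or neither of $\Gamma_0-\lk(c)$ and $\Gamma_1-\lk(c)$. Let $\hat S\subset\Gamma$ consist of $c$ and the image of $S$. Then $W_{\hat S}$ contains the preimage of $W_S$, so it suffices to see that it is coarsely contained in $P$. If $S\subset\lk(c)$, this holds because $c$ is a cone vertex of $\hat S$. In the other case $W_{S^\circ}$ contains reflections in walls on both sides of the wall of $c$. So a parabolic subgroup of $W$ containing $W_{S^\circ}$ contains $c$, hence $W_{\hat S^\circ}$.

Otherwise we may assume that $S\subset\Gamma_0$ contains some $s\notin\lk(c)$. If $C$ and $C'$ both met $\Gamma_1$, each would contain a path in $\Gamma_0$ from a neighbor of $s$ to a first vertex in $\lk(c)$. The mirror images of these paths and of $s$ would join $C$ to $C'$ outside $S$. So one of them, say $C$, lies in $\Gamma_0-\lk(c)$. The preimage of the component of $W_{\Gamma_c}-W_S$ given by $C$ is then a component of $W-W_S$.
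\end{proof}

\subsection{Closed subgroups}
For the rest of this section, $\Gamma'$ is a double, $W'=W_{\Gamma'}$, and $\phi\colon W\to W'$ is a quasiisometry. A \emph{maximal product} is a maximal essential parabolic subgroup with at least two factors.

\begin{lemma}\label{products}
If $\Gamma$ and $\Gamma'$ are irreducible, then $\phi$ and its coarse inverse send standard cosets of maximal products uniformly Hausdorff close to standard cosets of maximal products.
\end{lemma}
\begin{proof}
Let $\mathcal J$ be the set of such cosets in $W'$. No member is coarsely contained in another. By Theorem~\ref{huang}, the quasiaction of $W$ on $W'$ gives an action on $\mathcal J$. Since $\mathcal J$ is locally finite, there are finitely many orbits, and the stabilizer $H_J$ is at finite Hausdorff distance from $\phi^{-1}(J)$. It is undistorted and has no Morse elements, so by Theorem~\ref{cf} it lies virtually in a maximal product.

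Call a subgroup \emph{confined} if it is infinite and lies virtually in some $H_J$. We claim that the normalizer of a confined subgroup $N$ is confined. The coarse intersection of all $J\in\mathcal J$ that coarsely contain $\phi(N)$ is an unbounded standard coset $Z$, and finitely many $J_1,\dots,J_k$ suffice to give it. If $w$ normalizes $N$ then $wJ_1,\dots,wJ_k$ have the same coarse intersection, and they pass uniformly close to $\phi(w)$. So $\phi(w)$ is uniformly close to the union of the cosets parallel to $Z$. That union lies in a member of $\mathcal J$, which proves the claim.

Let $M$ be a maximal product containing a confined subgroup, and take $h$ of infinite order in that subgroup. Write $M=M_1\times M_2$ and $h=h_1h_2$, with $M_2$ infinite and $h_1$ of infinite order. Applying the claim to $\langle h\rangle$, $\langle h_1\rangle$, and $M_2$ in turn shows that $M$ is confined. By maximality, $M$ is commensurable to some $H_J$. It follows that every $H_J$ is commensurable to a maximal product.

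Finally, suppose a maximal product $M$ has finite intersection with every $H_J$. Each wall of $W'$ is dual to a single edge or has its carrier in some $J$. By (F2), for each $r$ the set $\phi(M)$ meets the $r$--neighborhoods of walls in uniformly bounded sets. As $M$ is 1--ended, one side of each wall contains only points of $\phi(M)$ uniformly close to the wall. Thus a wall separating two points of $\phi(M)$ is uniformly close to one of them. So $\phi(M)$ is bounded, which is absurd. Uniformity follows from finiteness of the number of orbits.
\end{proof}

Write $P_L$ for the region of a closed subgroup $L$. If $L$ is 2--ended, let $\mathsf N(L)$ be the set of 2--ended factors of $P_L$. These are the 2--ended closed subgroups whose regions coarsely contain $P_L$. Those whose regions are coarsely equal to $P_L$ form the \emph{bunch} $\mathsf B(L)$.

\begin{proposition}\label{closed}
There is a bijection $\Phi$ between the closed subgroups of $W$ and those of $W'$, preserving commutation, 2--endedness, $\mathsf N$, and $\mathsf B$, such that:
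\begin{enumerate}
\item $\phi(P_L)$ is uniformly Hausdorff close to $P_{\Phi L}$.
\item If $L$ is not 2--ended then $\phi$ sends its fibers uniformly close to those of $\Phi L$, and induces a quasiisometry $L\to\Phi L$.
\item If $L$ is 2--ended then $\phi$ sends standard flats with factors $\mathsf N(L)$ uniformly close to standard flats with factors $\mathsf N(\Phi L)$. For $\mathsf B=\mathsf B(L)$, restricting $\phi$ to a $\mathsf B$--flat and projecting to a $\Phi\mathsf B$--flat gives a quasiisometry $\phi_{\mathsf B}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Adapting a term from \cite{CDEK}, call a standard coset \emph{compliant} if it is obtained from a coset of $W_{\Gamma^\circ}$ by repeatedly replacing a factor by a coset of a maximal product in that factor. By Theorem~\ref{kkl} and Lemma~\ref{products}, $\phi$ matches compliant cosets up to uniform Hausdorff distance. By maximality and induction, their factors are closed.

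Every region $P_L$ is coarsely equal to a compliant coset. Indeed, suppose $P_L$ is coarsely contained in a compliant coset, and $L$ lies in its factor $T$. If $L=T$ we are done. Otherwise $\lk(L)^\circ$ meets $T$, because $L$ is closed, so we can replace $T$ by a maximal product and continue.

Hence the closed subgroups with region a given compliant coset $Z$ are the factors of $Z$ that are not factors of any coarsely larger compliant coset $Z_1$. A factor of $Z$ that is not 2--ended equals a factor $L_1$ of $Z_1$ exactly when the projection $Z\to L_1$ is onto and has the same fibers as the projection to the given factor. By Theorem~\ref{kkl}, $\phi$ respects this. The number of 2--ended factors common to several cosets is the dimension of the coarse intersection of their Euclidean factors. By inclusion--exclusion, the bunches with regions $Z$ and $\phi(Z)$ have the same size. Match them arbitrarily.

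This defines $\Phi$, and gives (1), (2), and the first part of (3). The set $\mathsf N(L)-\mathsf B(L)$ is a union of sets $\mathsf N(L_1)$. So $\phi$ and its inverse descend to the quotients by these directions, which gives the second part of (3).

Let $\hat L$ be the product of $L$ and the 2--ended factors of $P_L$. By Theorem~\ref{kkl}, $\phi(\hat L)$ is coarsely equal to $\widehat{\Phi L}$. Distinct closed subgroups $L,L_1$ commute if and only if $\hat L$ is coarsely contained in $P_{L_1}$ and $\hat L_1$ in $P_L$. So $\Phi$ preserves commutation.
\end{proof}

\begin{theorem}\label{ls}
$\Gamma$ is loosely separated, and $\Phi$ induces an isomorphism $\E(\Gamma)\to\E(\Gamma')$.
\end{theorem}
\begin{proof}
Let $M$ be a 2--ended closed subgroup. We claim that for large $R$ every component $\Omega$ of the complement of the $R$--neighborhood of $P_M$ projects to a set of diameter at most 1 in the line $M$. If not, $M$ preserves $\Omega$, by (F3). Now $\phi(\Omega)$ lies in one component of $W'-P_{\Phi M}$. The projection to the flat of $\mathsf B(\Phi M)$ is constant on that component, because in a double the walls of this flat have their carriers in $P_{\Phi M}$. This contradicts Proposition~\ref{closed}(3).

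Let $a,b\in\Gamma$ be nonadjacent, let $I=W_{\{a,b\}}$, and let $L$ be the closure of $I$. We find a fiber of a closed subgroup from which both ends of $I$ diverge, and that has a neighborhood separating them. If $L=I$ then, by the claim, any fiber of $L$ will do.

Otherwise $I$ is Morse in $L$, by Theorem~\ref{cf}. So its image in $\Phi L$ is close to a geodesic line. Take a wall crossing that line. It is close to a fiber of a closed subgroup $\Phi M\le\Phi L$, the closure of a pair of twins. Let $H$ be $P_M$ if $M$ is 2--ended, and the corresponding fiber of $M$ if not. If an end of $I$ stayed close to $H$ then either $I=M$, which is false because $I$ is not closed, or $I$ would commute with $M$. In the latter case $L$ would commute with $M$, contrary to $\Phi M\le\Phi L$. So the ends diverge from $H$, and a neighborhood of $H$ separates them. If $H=P_M$ then the claim lets us replace it by a fiber.

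Fibers are loose, so Lemma~\ref{visual} gives a loose cut separating the ends of $I$. It meets $I$, so we may take it to be $W_S$, with $b\notin S$, say. Let $C$ be the component of $b$ in $\Gamma-S$. By (F4), $a\notin C\cup\partial C$. So the loose set $\partial C$ separates $a$ from $b$.

By Lemma~\ref{active}, all 2--ended closed subgroups are active. By Lemma~\ref{visual}, any other closed subgroup is active if and only if its region contains two rays that diverge from a fiber and are separated by a neighborhood of that fiber. By Proposition~\ref{closed}, $\Phi$ preserves this property.
\end{proof}

\section{The graph of lines}\label{sec:lines}
From now on $\Gamma$ is loosely separated. A line $m$ has a subgroup $L_m$ and a region $P_m$, and $X_m\cong L_m$ denotes the space of its fibers. For $U\subset\E$ let $P_U=\bigcup_{m\in U}P_m$. Regions of adjacent lines meet, so $P_U$ is connected if $U$ is. Cliques of $\E$ have at most $\delta$ lines.

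For a standard coset $H$, let $\omega_H$ be the set of lines in the group of $H$, and let $D_H$ be the set of lines that commute with the essential part of that group. Every line of $D_H$ is adjacent to every line of $\omega_H$. If $H$ is loose then each of its vertices lies in the region of a line of $D_H$, by Lemma~\ref{active}.

\subsection{Cuts}

\begin{lemma}\label{cuts}
Let $H$ be a cut.
\begin{enumerate}
\item A fiber of a line $m\notin\omega_H$ meets at most one side of $H$.
\item Let $U$ be a connected set of at least two lines. If $U$ misses $\omega_H$ then $P_U$ meets exactly one side. So if $P_U$ meets both sides then $D_H\subset U\cup\partial U$.
\item Convex sets at distance more than $k\delta$ are separated by $k$ disjoint loose cuts, each separating the earlier ones from the later ones.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $H=W_S$ and $L\not\subset S$. Then $\lk(L)-S$ lies in one component of $\Gamma-S$, which gives (1). If the line has a neighbor outside $\omega_H$ then also $\lk(L)\not\subset S$, so $(L\cup\lk(L))-S$ is connected. The intersection of the regions of two adjacent lines outside $\omega_H$ is not contained in $H$. This gives (2).

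For (3), take a maximal chain of disjoint walls separating the two sets. It has more than $k$ members. The carriers of consecutive walls share a vertex, at which their labels are nonadjacent. A loose set separating the labels gives a cut between the two walls.
\end{proof}

\begin{lemma}\label{conn}
Let $P$ be a standard coset and let $m,m'$ be nonisolated vertices of $\E-\omega_P$. They lie in different components if and only if $P_m$ and $P_{m'}$ meet opposite sides of a cut coarsely contained in $P$.
\end{lemma}
\begin{proof}
One direction is Lemma~\ref{cuts}(2). Suppose there is no such cut. Take a neighbor $n\notin\omega_P$ of $m$. The powers of a Coxeter element of $L_n$ give a ray in a fiber of $m$ that diverges from $P$. Do the same for $m'$. Let $B$ be a convex neighborhood of $P$ meeting both fibers. By Lemma~\ref{visual}, the two rays are joined by a path $\gamma$ arbitrarily far from $B$.

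Call a cut $(H,\Omega)$ \emph{useful} if it is loose, $H\cup\Omega$ misses $B$, and $D_H\not\subset\omega_P$. We claim that each edge of $\gamma$ lies in a useful $\Omega$. Lemma~\ref{cuts}(3) gives cuts $H_0,\dots,H_\delta$, in this order, between $B$ and the edge. Choose $n_j\in D_{H_j}$ with a fiber meeting $H_j$. If $n_j\in\omega_P$ then this fiber meets $P$, so $n_j\in\omega_{H_i}$ for $i<j$, by Lemma~\ref{cuts}(1). The $n_j$ do not form a clique, so some $n_j\notin\omega_P$. The component of $W-H_j$ containing the edge, with its frontier, is useful.

Cover the edges of $\gamma$ by maximal useful sets $\Omega$. By maximality, $H$ is also the frontier of the component $\Omega_B$ of $W-H$ containing $B$. Suppose two distinct maximal sets $\Omega,\Omega'$ intersect. Then $H'$ meets $\Omega$ and $H$ meets $\Omega'$. Also $H'$ meets $\Omega_B$, since otherwise $\Omega_B\subset\Omega'_B$ and $H$ would miss $\Omega'$. So we may take $H=W_S$ and $H'=W_{S'}$, with $S'$ meeting two components of $\Gamma-S$. Then $\lk(S'^\circ)\subset S$, so $D_{H'}\subset\omega_H$.

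Choosing a line in $D_H-\omega_P$ for each successive $\Omega$ therefore gives a path in $\E-\omega_P$. The fiber of $m$ meets both sides of the first cut, so $m\in\omega_H$ is adjacent to the first line. Likewise $m'$ is adjacent to the last.
\end{proof}

\subsection{Sectors}\label{sec:sectors}
A separator is \emph{free} if it is the link of a free line. A component is \emph{large} if it has more than one line.

\begin{lemma}\label{sectors}
Let $\omega$ be a separator of $\E$. After a translation:
\begin{enumerate}
\item There is an essential loose $F$ such that $\omega$ is the set of lines in $W_F$, and $W_F$ is their parabolic closure. So $\lk(\omega)$ is the set of lines in $W_E$, where $E=\lk(F)$. We call $R_\omega=W_F\times W_E$ the \emph{region} of $\omega$.
\item If $U$ is a large full component, then its \emph{footprint} $Z_U=\pi_{R_\omega}(P_U)$ is a standard coset. Its group is the stabilizer of $U$, and contains $W_F$. There are finitely many $W_E$--orbits of large sectors with boundary $\omega$, and each is infinite. A sector that misses $\lk(\omega)$ has finite stabilizer in $W_E$.
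\item If $\omega$ is not free then $\lk(\omega)$ lies in one component of $\E-\omega$.
\item If $\omega$ is free then $W_E$ has a finite index subgroup $G=G_1*\dots*G_r*\F$, where $\F$ is free of rank at least 2 and the $G_i$ are the stabilizers of representatives of the $G$--orbits of large sectors with boundary $\omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\omega=\partial U$ with $U=U(\ell,m)$. If $U=\{m\}$, take $F=\lk(L_m)^\circ$; its factors contain lines by Lemma~\ref{active}. Otherwise, by (F3), we may assume that $P_U$ projects to a special subgroup $W_T$ of $P_\ell$. Let $F=(T\cap\lk(L_\ell))^\circ$. By (F1), every line of $\omega$ lies in $W_F$.

If a loose cut $H$ through $1$ separates two vertices of $F$, then $\ell\in\omega_H$ and $P_U$ meets both sides. So $D_H\subset\omega$, by Lemma~\ref{cuts}(2). Using the cuts that witness activity, we see that every line of $W_F$ is in $\omega$. Using two nonadjacent vertices of a factor of $F$, we see that this factor contains a line. In both cases the parabolic closure of $\omega$ is normal in $W_F$ and meets every factor, so it is $W_F$.

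(2) The assertions about $Z_U$ follow from (F3) and (1). By Lemma~\ref{conn}, two large full components are separated by a cut $H$ with $\omega_H\subset\omega$. Fullness forces $\omega_H=\omega$, so $H\subset R_\omega$, and the footprints lie in opposite closed sides. Only finitely many cuts contain $1$, so only finitely many footprints do. Hence there are finitely many orbits.

Let $Z_U=W_{F\cup T}$ with $T\subset E$. If a loose cut $H$ through $1$ separates two vertices of $T$ then $D_H\subset U\cap\lk(\omega)$, by Lemma~\ref{cuts}(2). So $U$ meets $\lk(\omega)$ if $W_T$ is infinite. If $W_T$ has finite index in $W_E$ then $U\supset\lk(\omega)$, and $U$ is not a sector.

(3) If $\omega$ is the link of a rigid line then $\lk(\omega)$ is that line. If it is the link of no line, and $\lk(\omega)$ meets two components, then Lemma~\ref{conn} gives a set $S$ with $S^\circ=F$ that separates two vertices of $E$. The factor of $E^\circ$ containing them gives a line with link $\omega$, a contradiction.

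(4) Split $\Gamma$ repeatedly along sets $F\cup K$ that separate vertices of $E$, with $K\subset E$ a clique. This gives a nontrivial splitting of $W_E$ over finite groups. The vertex groups are subgroups $W_T$ such that no $F\cup K$ separates two vertices of $T$. By Lemma~\ref{cuts}(2), stabilizers of large sectors are elliptic.

Conversely, let $c,d\in T$ be nonadjacent, and let $H=W_S$ be a loose cut separating them. Then $S^\circ\supsetneq F$. Let $L\subset\lk(S^\circ)$ be active. We claim $L\subset T$. If not, some $F\cup K$ has a component $C$ that meets $L$ and misses $T$. The set $(S\cup L)-(F\cup K)$ is connected, so it lies in $C$. A shortest path from $c$ to $d$ avoiding $F\cup(K\cap S)$ avoids $C$, since $K$ is a clique. So it avoids $S$, a contradiction.

By Lemma~\ref{conn}, the $W_T$--translates of a line with subgroup $W_L$ lie in one large sector, which $W_T$ therefore stabilizes. Any large sector stabilized by $W_T$ contains $D_H$, so it is this one. Thus the infinite vertex stabilizers correspond bijectively to the large sectors with infinite stabilizer. Since $W_E$ is residually finite and not 2--ended, it has a torsion-free finite index subgroup whose quotient graph has rank at least 2.
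\end{proof}

The \emph{fibers} of $\omega$ are the cosets of $W_F$ in $R_\omega$. They form a space $X_\omega\cong W_E$. If $\omega=\lk(m)$ then $X_\omega$ and $X_m$ differ by a finite factor, which we ignore. The sectors that are not large are single free lines.

If $K=\lk(\omega)$ is not a clique then $X_\omega$ is nonamenable. If $K$ is a clique then it consists of rigid lines, and $X_\omega$ is $\prod_{\ell\in K}X_\ell=\Z^K$ up to a finite factor. The footprint of a sector then gives a bounded subset of $\Z^K$, its \emph{position}. So a $W_E$--invariant set $\tau$ of sectors with boundary $\omega$ has a rational density $w(\tau)$.

A \emph{piece} of $\omega$ is a nonempty set $U\cap\lk(\omega)$, where $U$ is a component of $\E-\omega$. If $\E$ is connected, we also count $\E$ as a piece of $\emptyset$, with footprint $W$. A separator of a subset of a piece properly contains $\omega$, and its link lies in the piece.

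\subsection{Convex sets of lines}
\begin{definition}
A finite set $T\subset\E$ is \emph{convex} if, for each separator $\omega$ of $T$, it contains a maximal clique of $\lk(\omega)$, and contains one in each component of $\E-\omega$ that meets both $T$ and $\lk(\omega)$.
\end{definition}

The intersection of a convex set with a piece is convex. For a finite convex $B\subset W$, let $T(B)$ be the set of lines whose regions meet $B$. Free lines are taken with indices in a fixed finite set, usually $\{0,1\}$.

\begin{lemma}\label{ball}
The region of each separator of $T(B)$ meets $B$, as does the footprint of each of its large full components that meets $T(B)$. The set $T(B)$ is convex. A finite set has finitely many separators, and no line lies in an infinite strictly decreasing sequence of sectors.
\end{lemma}
\begin{proof}
Let $m,m'\in T(B)$ lie in distinct full components of $\omega$. If $\{m\}$ is a component then $R_\omega=P_m$. If both components are large, they are separated by a cut in $R_\omega$, which must meet $B$. Projecting a vertex of $P_m\cap B$ to $R_\omega$ gives a vertex of $B$ in the footprint. By (F1), the regions of a maximal clique of $\lk(\omega)$ have a common vertex in $R_\omega$. The groups of $R_\omega$ and of a footprint act transitively on them, so convexity follows. So does finiteness.

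Suppose $U_1\supsetneq U_2\supsetneq\cdots$ all contain $m$. Chains of separators have length at most $|\Gamma|+1$. Let $Z$ be maximal among $\emptyset$ and the separators contained in infinitely many $\partial U_i$. Pass to a subsequence with $Z\subsetneq\partial U_i$ for all $i$, and write $U_1=U(\ell,m)$. The boundary of the component of $\ell$ in $\E-\partial U_i$ is a separator of $\{\ell,m\}$. It contains $Z$ properly, since $\ell$ and $m$ are joined through $\partial U_1-Z$. One such separator occurs infinitely often, contrary to the choice of $Z$.
\end{proof}

\begin{lemma}\label{chain}
Let $T$ be convex and let $Z\subset\E$ have nonempty link. Let $f$ be a function on the components of $\E-Z$ that meet $T$, with $f(m)\neq f(m')$ for some $m,m'\in T$. Then there are a separator $\omega\subset Z$ of $T$, a component $U$ of $\E-Z$ that meets $T$ and is a sector with boundary $\omega$, and a line $n\in T\cap\lk(\omega)-Z$, such that $f(U)\ne f(n)$.

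If each pair in $T$ has at most $c$ separators, then $\omega$ can be taken from a list that is independent of $Z$ and $f$, and whose length is bounded in terms of $c$ and $\Gamma$.
\end{lemma}
\begin{proof}
Let $U_0\ni m$ and $U\ni m'$ be the components, and let $\omega=\partial U$. By symmetry, assume $\partial U_0$ is not a proper subset of $\omega$. No maximal clique of $\lk(\omega)$ lies in $Z$, since $\emptyset\ne\lk(Z)\subset\lk(\omega)$.

If $\partial U_0=\omega$, take any $n\in T\cap\lk(\omega)-Z$. One of $U_0$ and $U$ will do. Otherwise the component $U_1\supset U_0$ of $\E-\omega$ meets $Z$, so it contains $\lk(Z)$ and is full. Take $n\in T\cap\lk(\omega)\cap U_1-Z$. If $f(n)=f(U)$, replace $m'$ by $n$ and repeat. The boundary of the component of $n$ in $\E-Z$ properly contains $\omega$, so the number of steps is bounded. At each step we choose a separator of the current pair, and a line in a clique that can be fixed in advance. This bounds the list.
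\end{proof}

A \emph{marking} of a convex set $T$ assigns a fiber $H_m$ to each of its lines and a fiber $H_\omega$ to each of its separators. It is \emph{$r$--coherent} if each $H_\omega$ comes within $r$ of $H_n$ for all $n\in T\cap\lk(\omega)$, and within $r$ of the footprint of each large full component that meets $T$.

\begin{lemma}\label{small}
Let $T$ be convex and $r$--coherently marked, with at most $c$ separators for each pair. Then some vertex is within $R$ of every $H_m$, where $R$ is computable from $\Gamma$, $c$, and $r$.
\end{lemma}
\begin{proof}
By (F1) and Lemma~\ref{cuts}(3), it suffices to bound the number of loose cuts $H$ that have $H_m$ and $H_{m'}$ in opposite sides. By Lemma~\ref{cuts}, we can assign a closed side $f(U)$ to each component $U$ of $\E-\omega_H$ meeting $T$, so that it contains $P_U$ if $U$ is large and $H_n$ if $U=\{n\}$.

Apply Lemma~\ref{chain} with $Z=\omega_H$. Since $\omega\subset\omega_H$, the cut contains a fiber of $\omega$. So $f(U)$ contains the footprint of $U$ if $U$ is large. By coherence, $H_\omega$ comes within $r$ of both closed sides. As the group of $H_\omega$ preserves $H$, the cut passes within $r$ of every vertex of $H_\omega$. There are boundedly many such cuts for each $\omega$ in the list.
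\end{proof}

\section{Recognizing extension graphs}\label{sec:recog}

\subsection{Chambers}
The \emph{type} of a sector is its orbit under $W$ together with the parity preserving permutations of indices of free lines. There are finitely many types. An equivalence relation $\sim$ on sectors is \emph{admissible} if it relates only parallel sectors, it depends only on their types, and it relates a free line only to free lines of the same parity. All its classes are infinite. Fix such a relation.

\begin{definition}
A \emph{transversal} is a set of lines that meets at most one sector in each class. A \emph{chamber} is a finite transversal $\Theta$ such that each line outside $\Theta$ lies in a sector that is equivalent to, and different from, a sector of $\Theta$.

Let $U$ be a sector of a transversal $\Theta$, and let $U\ne U'\sim U$. A transversal $\Theta'$ \emph{replaces $U$ by $U'$} if there is a graph isomorphism $\sigma\colon\Theta\to\Theta'$ that fixes $\Theta-U$ and sends $\Theta\cap U$ into $U'$, such that for each sector $V=U(\ell,m)$ of $\Theta$, with $V'=U(\sigma\ell,\sigma m)$, one of the following holds:
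\begin{equation}\label{repl}
V'=V;\qquad V\subset U\text{ and }V'\subset U';\qquad \ell\in U\text{ and }V\supsetneq U'.
\end{equation}

A \emph{labelling} of a family of chambers by a chamber $\Theta_0$ is a map $q$ from their union to $\Theta_0$ with two properties. On each chamber it is a graph isomorphism inducing a bijection $U(\ell,m)\mapsto U(q\ell,qm)$ of sectors. Equivalent sectors of the chambers have the same image.
\end{definition}

\begin{lemma}\label{walk}
There is no infinite sequence of successive replacements of sectors $U_i$ by $U_i'$ in a finite transversal such that all $U_i'$ contain a fixed line $m$.
\end{lemma}
\begin{proof}
Consider the sectors of the current transversal that contain $m$. Their number is bounded. By \eqref{repl}, step $i$ gains $U_i'$, and loses only sectors that properly contain $U_i'$. So all but finitely many $U_i'$ properly contain a later one. This contradicts Lemma~\ref{ball}.
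\end{proof}

\subsection{The local criterion}
\begin{proposition}\label{recog}
Let $\C$ be a family of chambers of size at most $N$, and let $\Theta_0\in\C$. Suppose:
\begin{enumerate}[(a)]
\item any sector of a member of $\C$ can be replaced by any equivalent sector, within $\C$;
\item the members of $\C$ contained in any convex set of size at most $2^\delta N$ have a labelling by $\Theta_0$.
\end{enumerate}
Then $\E\cong\Theta_0^e$, the blocks of the graph $\Theta_0$ correspond to its sectors in $\E$, and parallel sectors are equivalent if and only if they have the same label. If the labellings in (b) preserve a given coloring of the classes, then each sector has the color of its label.
\end{proposition}
\begin{proof}
\emph{Step 1: Coordinates.} We define an integer $\pi_\ell(U)$ for each sector $U$ and each $\ell\in\lk(\partial U)-U$, and write $\pi_\ell(m)=\pi_\ell(U(\ell,m))$. For each separator $\omega$ we also define a CAT(0) cube complex $Y_\omega$ with vertices in $\Z^{\lk(\omega)}$. For each sector $U$ with boundary $\omega$, the numbers $\pi_\ell(U)$ will be coordinates of one vertex of $Y_\omega$.

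Suppose this is done for all separators properly containing $\omega$, and let $\Omega$ be a piece of $\omega$. Call $y\in\Z^\Omega$ \emph{consistent} if, for all distinct nonadjacent $\ell,m$, we have $y_\ell=\pi_\ell(m)$ or $y_m=\pi_m(\ell)$. Arbitrary coordinates on a maximal clique $\kappa$ of $\Omega$ extend to a \emph{clique tuple}, by $y_\ell=\pi_\ell(\kappa-\lk(\ell))$.

Clique tuples are consistent. This is clear if $\ell$ or $m$ is in $\kappa$. Otherwise let $U$ and $V$ be the components of $\E-\st(\ell)$ and $\E-\st(m)$ that meet $\kappa$. We are done if $m\in U$ or $\ell\in V$. If neither holds then $U=V$, and we use consistency of the vertices of $Y_{\partial U}$.

Two clique tuples differ in finitely many coordinates. To see this, put both cliques in a convex set $T\subset\Omega$. If the tuples differ at $\ell\notin T$, apply Lemma~\ref{chain} to $Z=\lk(\ell)$ and $f=\pi_\ell$. It shows that $\ell$ distinguishes two members of a fixed finite set of vertices of $Y_{\omega'}$, for one of the finitely many separators $\omega'$ of $T$.

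The partitions $y_\ell\lessgtr t+\frac12$ thus make the clique tuples a space with walls. Let $Y_\Omega$ be the dual CAT(0) cube complex \cite{Sag,CN}. Its vertices are the consistent tuples at finite distance from the clique tuples. Set
\[\Lambda(y)=\{m\mid y_\ell=\pi_\ell(m)\text{ for all }\ell\notin\st(m)\}.\]
The edges at $y$ change a coordinate in $\Lambda(y)$ by $\pm1$, and cubes correspond to cliques. If $m\notin\Lambda(y)$, then the first edge towards the convex set $\{y'\mid m\in\Lambda(y')\}$ gives
\begin{equation}\label{first}
\ell\in\Lambda(y)-\st(m)\quad\text{with}\quad y_\ell\ne\pi_\ell(m).
\end{equation}
This $\ell$ is adjacent to every neighbor of $m$ in $\Lambda(y)$. So maximal cliques of $\Lambda(y)$ are maximal in $\Omega$.

If $\omega$ is not free then it has one piece. Let $Y_\omega$ be the complex of that piece, and attach the sectors of each class bijectively to its vertices. If $\omega$ is free, represent each sector by the complex of its piece, or by a point if it has no piece. Glue these at vertices, in the pattern of a tree, so that each vertex lies in exactly one sector from each class. This is possible because the classes are countably infinite and two of them consist of free lines. In both cases let $\pi_\ell(U)$ be the $\ell$--coordinate of the vertex nearest to $U$ in the piece containing $\ell$. Then $Y_\omega$ again consists of the consistent tuples at finite distance from the clique tuples.

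At the end we have a complex $Y$ with vertices in $\Z^\E$.

\emph{Step 2: $\Lambda(y)\in\C$ for every vertex $y$ of $Y$.} The restriction of $y$ to $\lk(\omega)$ is a vertex of $Y_\omega$. So $y$ \emph{chooses} exactly one sector $U$ in each class, namely the one with $\pi_\ell(U)=y_\ell$ for all $\ell\in\lk(\partial U)-U$. A line is in $\Lambda(y)$ if and only if all sectors containing it are chosen. In particular, $\Lambda(y)$ is a transversal.

Any finite transversal lies in a member of $\C$. Indeed, by (a) and Lemma~\ref{walk} we can acquire its lines one at a time, and the replaced sectors contain none of its lines. Since sizes are bounded, $\Lambda(y)$ lies in some $\Theta\in\C$.

Consider the sectors $U(\ell,m)$ with $\ell\in\Lambda(y)$ and $m\in\Theta$. Call one \emph{good} if it is not contained in an unchosen one. Take $\Theta$ with as many good sectors as possible. If $\Theta\ne\Lambda(y)$ then, by \eqref{first}, there is a maximal unchosen sector $U$ of this form. Replace it by the chosen $U'\sim U$. The new chamber contains $\Lambda(y)$, and by \eqref{repl} good sectors stay good. A sector of this form that properly contains $U'$ also properly contains $U$, so it is chosen. Thus $U'$ is a new good sector, a contradiction.

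\emph{Step 3: For a cube $Q$ of $Y$, the set $\Lambda(Q)=\bigcup_{y\in Q}\Lambda(y)$ is convex.} Let $m\in\Lambda(y)$ and $m'\in\Lambda(y')$ lie in distinct full components $U,U'$ of $\omega$, with $y,y'\in Q$. Take a maximal clique $\kappa$ at the restriction of $y$ to $Y_\omega$. If $U$ has a piece, the restriction lies in it, and we take $\kappa\subset U$.

Let $n\in\kappa$ and $\ell\notin\st(n)$. If $\ell\in\lk(\omega)$ then $\pi_\ell(n)=y_\ell$. Otherwise one of $U,U'$ misses $\st(\ell)$ and is joined to $n$ through $\omega-\st(\ell)$, so $\pi_\ell(n)\in\{y_\ell,y'_\ell\}$. Thus no wall separates $Q$ from $\{z\mid n\in\Lambda(z)\}$, and $\kappa\subset\Lambda(Q)$.

\emph{Step 4: Labels.} Let $y,y'$ be joined by an edge in the direction $\ell$. Then $\Lambda(y)$ and $\Lambda(y')$ agree in $\st(\ell)$. Any other $m\in\Lambda(y)$ lies in just one sector not chosen by $y'$, namely $U(\ell,m)$. As $\Lambda(y')$ is a chamber, that sector is equivalent to a sector of $\Lambda(y')$. So $\sim$ matches the components of $\E-\st(\ell)$ met by the two chambers.

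We construct isomorphisms $q_y\colon\Lambda(y)\to\Theta_0$, respecting sectors and colors, that agree across each such edge on $\st(\ell)$ and on matched components. Use induction on the distance to a base vertex. The edges from $y$ towards the base vertex span a cube $Q=\{0,1\}^k$, with $y=(1,\dots,1)$. By Step 3 and (b), the chambers of $Q$ have a labelling $q$. Write $q_z=\alpha_z\circ q$ for $z\in Q-\{y\}$. We may assume $\alpha_0=1$.

Let $v_i\in\Theta_0$ label the $i$--th direction. Let $A_i$ be the group of automorphisms of $\Theta_0$ that fix $\st(v_i)$ pointwise and fix each sector $U(v_i,\cdot)$. The condition on an edge $zz'$ in direction $i$ is $\alpha_z^{-1}\alpha_{z'}\in A_i$. The $A_i$ fix all $v_j$, so they normalize each other. Hence the solutions with values in $A_1\cdots A_k$ form a group under pointwise multiplication.

For $j=1,\dots,k$ in turn, let $\beta_j$ be the pullback of $\alpha$ under projection to the face $z_j=0$, and replace $\alpha$ by $\beta_j^{-1}\alpha$. Each $\beta_j$ is a solution on all of $Q$, and at the end $\alpha=1$. So $\beta_1\cdots\beta_k$ extends the original $\alpha$ to $y$, and defines $q_y$.

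The $q_y$ give a covering map from $Y$ to the Salvetti complex of $A_{\Theta_0}$. So $\E\cong\Theta_0^e$. The matching across edges shows that parallel sectors with the same label are equivalent. Conversely, parallel sectors with different labels are inequivalent, since each $\Lambda(y)$ is a transversal.
\end{proof}

\section{Establishing that a graph is RAAGedy}\label{sec:suff}
Assume (LS), (EG), and (D). In this section a \emph{class} is the set of sectors with a given boundary and label.

For each rigid line choose an affine map $\phi_\ell\colon X_\ell\to\mathbb R$ of slope $\lambda(\ell)$. Under $\prod_{\ell\in K}\phi_\ell$, the positions of a flat class with label $C$ become a periodic multiset of density $\mu(C)$. Both this multiset and $\mu(C)$ copies of $\Z^K$ index partitions of $\mathbb R^K$ into nearby bounded sets of volume $1/\mu(C)$. By Hall's marriage theorem they are matched with bounded displacement. The bound is uniform, since $\lambda$ takes finitely many values. So the class splits into $\mu(C)$ \emph{unit sets}, each matched with $\Z^K$ with uniformly bounded displacement.

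\subsection{Repeating blocks}
\begin{lemma}\label{repeat}
There are a finite graph $\tilde\Delta$ and an isomorphism $\E\to\tilde\Delta^e$ whose flat classes are the unit sets, and whose other classes are unchanged.
\end{lemma}
\begin{proof}
Let $C$ be minimal among blocks with $\mu(C)>1$, and let $F=\partial C$. Let $\Delta'$ be the union of $\mu(C)$ copies $\Delta_i$ of $\Delta$ along $\Delta-C$. As in Lemma~\ref{ext}, $\Delta'^e$ is a tree of parts, now with $\mu(C)$ kinds of inner part. At each translate of $F^e$ there are one outer part and infinitely many inner parts of each kind. Working outwards in the tree, we get an isomorphism $\Delta'^e\to\Delta^e$ that is a translation on each part and, at each translate of $F^e$, matches the kinds with the unit sets.

A component of $\Delta'-\st(v)$ meets some $\Delta_i$ that contains $v$. Otherwise $v$ would be in a copy of $C$ and adjacent to all of $F$, although $C$ is flat. So, as in Lemma~\ref{ext}(4), the $\Delta'$--label of a sector determines its $\Delta$--label. Two parallel blocks of $\Delta'$ with the same $\Delta$--label do not meet a common $\Delta_i$. Hence they lie in different copies of $C$, their boundary is in $F$, and they are copies of $C$. So no other class is split.

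Let $C'\ne C$ have $\mu(C')>1$, so $C'\not\subset C$. We claim $K(C')$ misses $C$. If not, $\partial C'\subset C\cup F$. If $C'$ meets $F$ then it contains $K(C)$, so it faces $C$. If $C'$ misses $F$ then $\partial C'\subset F$, so $K(C')\supset K(C)$ is not a clique. This proves the claim.

It follows that the copies of $C'$ form a single flat block of $\Delta'$, with the same $K(C')$, and no two of these blocks face each other. Now use induction on the number of blocks with $\mu>1$.
\end{proof}

\subsection{Building the quasiisometry}
\begin{proposition}\label{suff}
$W$ is quasiisometric to $A_{\tilde\Delta}$.
\end{proposition}
\begin{proof}
Write $\Delta$ for $\tilde\Delta$ and $\Phi\colon\E\to\Delta^e$ for the isomorphism. We first identify $\Delta^e$ with $\E(\double(\Delta))$. The closure of each pair of twins is active. Conversely, the link of a larger active set gives a separator of $\Delta^e$ whose link meets two components. By Lemma~\ref{sectors}(3), applied in $\E$, this separator is the link of a vertex. So Section~\ref{sec:lines} applies on both sides.

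We treat separators according to the set $F\subset\Delta$ of labels of their vertices, by decreasing $|F|$. We alter $\Phi$ as we go, without changing classes, and construct uniform quasiisometries $\phi_\omega\colon X_\omega\to X_{\Phi\omega}$. For a free line put $\phi_m=\phi_{\lk(m)}$. We require, with uniform errors:
\begin{enumerate}[(i)]
\item $\phi_\omega$ sends the footprint of each large full component $U$ close to that of $\Phi U$;
\item for $m\in\lk(\omega)$, the map $\phi_\omega$ sends the trace in $X_\omega$ of a fiber $H$ of $m$ close to the trace of $\phi_m(H)$.
\end{enumerate}

\emph{Pieces.} Let $\Omega=U\cap\lk(\omega)$ be a piece with $U$ large, or the piece $\E$ of $\emptyset$. Take a vertex $x$ in a finite convex set $B\subset Z_U$. By Lemma~\ref{ball}, the fibers nearest to $x$ mark the convex set $T(B)\cap\Omega$ coherently. Its separators properly contain $\omega$, so they have been treated. By (i) and (ii), the maps $\phi_m$ and $\phi_{\omega'}$ carry this marking to a coherent marking of the image. By Lemma~\ref{small} and (F1), some vertex $x'$ of $Z_{\Phi U}$ is close to the marks of all lines of the image. The constants depend only on the diameter of $B$.

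The set $T(\{x\})\cap\Omega$ contains a maximal clique of $\lk(\omega)$. By Lemma~\ref{active}, its centralizer in $W_E$ is finite. So the marks of this clique determine the image of $x'$ in $X_{\Phi\omega}$ up to bounded error. Taking $B$ to be an edge shows that $x\mapsto x'$ is coarsely Lipschitz modulo fibers. The same construction for $\Phi^{-1}$ gives a coarse inverse, as we see by taking a ball about $x'$ that meets the marks of the clique. We obtain a uniform quasiisometry between the images of the footprints in $X_\omega$ and $X_{\Phi\omega}$. By construction it satisfies (ii) for $m\in\Omega$.

\emph{Attaching sectors.} We now construct $\phi_\omega$ so that it matches the footprints in each class bijectively with those in the image class.
\begin{itemize}
\item If $\lk(\omega)$ is a clique, use $\prod\phi_\ell$ and the fact that the classes are unit sets.
\item If $\omega$ is free, apply Lemma~\ref{sectors}(4) and Lemma~\ref{pw} on both sides. The colors are the labels $C$ of large sectors, and the groups $H_j$ are the $A_{C\cap\lk(F)}$. On the Coxeter side use the maps just constructed, and on the Artin side use translations. The coloring is legitimate by (EG).
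\item Otherwise $\lk(\omega)$ is a single piece, and we use its map. By (EG) and Lemma~\ref{sectors}(2), each class is a net of bounded multiplicity in the nonamenable space $X_\omega$. Apply Theorem~\ref{whyte}.
\end{itemize}
The only defect is that $\phi_\omega$ may send a sector $U$, with its piece, to $t_U\Phi U$ instead of $\Phi U$. Here $t_U\in A_\Delta$ centralizes $\Phi\omega$, and $\Phi U\mapsto t_U\Phi U$ permutes each class.

\emph{Correcting $\Phi$.} Take the blocks $C$ with $\partial C=F$ one at a time, and use the tree of Lemma~\ref{ext}. For a part $N$ at a separator $\omega$ of this tree, let $t_{\omega,N}$ be the corresponding $t_U$ if $N$ is inner, and $1$ if $N$ is outer. Working outwards, choose $a_\omega,a_N\in A_\Delta$ with $a_N=a_\omega t_{\omega,N}$. The translations $a_N$ define a label preserving automorphism of $\Delta^e$. Compose $\Phi$ with it and $\phi_\omega$ with $a_\omega$. This removes the defect for the label $C$.

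A separator treated earlier has a vertex not labelled in $F$. The star of that vertex lies in one part, contains the link of the separator, and meets all of its full components. So its data move by a single translation, and (i) and (ii) persist. The maps $\phi_\ell$ are composed with isometries. These are well defined because $t_{\omega,N}$ centralizes $\omega$.

At the last step, $\omega=\emptyset$, we obtain a quasiisometry $W\to A_\Delta$.
\end{proof}

\section{Necessity of the conditions}\label{sec:nec}
Let $\phi\colon W\to W'$ be as in Section~\ref{sec:ls}. By Theorem~\ref{ls} we identify $\E$ with $\E(\Gamma')$, so that both groups act on it. Primes refer to the geometry of $W'$.

\subsection{Densities}
A \emph{scale} is a positive function $\lambda$ on the rigid lines. For a periodic set $\tau$ of parallel flat sectors, with clique $K$, put $w^\lambda(\tau)=w(\tau)/\prod_{\ell\in K}\lambda(\ell)$.

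\begin{lemma}\label{jac}
There is a scale $\lambda'$ such that $w^{\lambda'}(\tau)=w'(\tau)$ whenever $\tau$ is invariant under the stabilizers of its boundary in both $W$ and $W'$.
\end{lemma}
\begin{proof}
Fix a nonprincipal ultrafilter on $\mathbb N$. For a bunch $\mathsf B$, let $j_{\mathsf B}$ be the ultralimit of $|\phi_{\mathsf B}^{-1}(Q_r)|/|Q_r|$, where $Q_r$ is the cube of radius $r$. It is finite and positive, and does not change if $\phi_{\mathsf B}$ is moved a finite distance.

Lines in a bunch have the same star, so $K$ is a union of bunches $\mathsf B_1,\dots,\mathsf B_k$. Order them compatibly with coarse inclusion of regions, smaller first. Restrict $\phi$ to a $K$--flat and project to a $K$--flat of $W'$, obtaining $f=(f_1,\dots,f_k)$. By Proposition~\ref{closed}(3), after a bounded perturbation $f_i$ depends only on the coordinates $x_1,\dots,x_i$. For fixed $x_1,\dots,x_{i-1}$, it is at finite distance from $\phi_{\mathsf B_i}$.

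Let $Q=\prod Q_{r_i}$, and take ultralimits in $r_k,\dots,r_1$, in that order. Then $|f^{-1}(Q)|/|Q|$ tends to $\prod j_{\mathsf B_i}$. The same holds if the radii are changed by constants, so the boundary of $f^{-1}(Q)$ is negligible.

A sector $U$ contains a line whose region passes uniformly close to the position of $U$ in our flat. By Proposition~\ref{closed}(1), $f$ sends this position uniformly close to the position of $U$ in $W'$. Counting the members of $\tau$ over $Q$ gives $w'(\tau)=w(\tau)\prod j_{\mathsf B_i}$. Set $\lambda'(\ell)=j_{\mathsf B}^{-1/|\mathsf B|}$ for $\ell\in\mathsf B$.
\end{proof}

\subsection{Interchangeable sectors}
Consider automorphisms $g$ of $\E$ equipped with positive multipliers $c_\ell$ at the rigid lines. They act on scales by $(g\lambda)(g\ell)=c_\ell\lambda(\ell)$. Say $g$ is \emph{trivial} on a set if it fixes its lines, with multipliers 1. If $g$ is trivial on $\partial U$ and $gU\ne U$, the associated \emph{swap} is $g$ on $U$, is $g^{-1}$ on $gU$, and is trivial elsewhere.

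Let $W$ act fixing the constant scale, and let $W'$ act fixing $\lambda'$. Let $\G$ be the smallest group that contains $W$, $W'$, and the parity preserving permutations of indices, and is closed under forming swaps. Put $U\sim U'$ if some $g\in\G$ is trivial on $\partial U$ and has $gU=U'$. This relation is $\G$--invariant, and is admissible for both $W$ and $W'$.

\begin{lemma}\label{balanced}
$w^{g\lambda}(g\tau)=w^\lambda(\tau)$ for all $g\in\G$, all scales $\lambda$, and all flat classes $\tau$.
\end{lemma}
\begin{proof}
This holds for $W$, and for $W'$ by Lemma~\ref{jac}. Suppose it holds for $g$, and let $\sigma$ be the swap of $U$ and $gU$. Let $\omega$ be the boundary of $\tau$. If some $n\in\omega$ is not in $\partial U$, then $\sigma$ agrees with $g$, $g^{-1}$, or $1$ on $\st(n)$. This star contains $\lk(\omega)$ and meets every member of $\tau$, so we are done. Otherwise the clique $\lk(\omega)$ contains $\lk(\partial U)$, so it misses $U$ and $gU$. Then $\sigma$ is trivial on $\omega\cup\lk(\omega)$, and it preserves $\tau$.
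\end{proof}

A \emph{shuffle} at a separator $\omega$ is an automorphism of $\E$ that acts on each large full component by an element of $W_E$, permutes the free lines with link $\omega$ preserving parity, and fixes everything else. Up to indices, it agrees with an element of $W$ on the star of each line outside $\omega$. A sector with boundary in $\omega$ is either a component of $\E-\omega$ or is preserved. So shuffles preserve types of sectors.

\begin{lemma}\label{move}
Every finite transversal is moved into $T'(\{1\})$ by an element of $\G$ that is a product of $W'$--shuffles. So transversals have bounded size.
\end{lemma}
\begin{proof}
Suppose the region of a line $m$ of the transversal misses $1$. The wall of some generator $a$ separates it from $1$. Let $U$ be the component of $m$ in the complement of the lines of $W'_{\lk(a)}$. By Lemma~\ref{cuts}(2), applied to the cut $aW'_{\lk(a)}$, the regions of all lines of $U$ lie beyond that wall. So $U$ misses the line given by $a$ and its twin, and it is a sector. The swap of $U$ and $aU$ decreases the sum of the distances from $1$ to the regions of the transversal. Repeat, and finally permute indices.
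\end{proof}

\begin{lemma}\label{fold}
The maximal transversals are chambers, and they satisfy (a) of Proposition~\ref{recog}. Any finite family of them has a labelling by any one of them. On each member the labelling is given by an element of $\G$, and the multipliers of these elements agree on overlaps.
\end{lemma}
\begin{proof}
Let $\sigma$ swap a sector $U$ of a transversal $\Theta$ with $U'$. We check \eqref{repl} for $V=U(\ell,m)\not\subset U$. It contains a line fixed by $\sigma$, so $\sigma V=V$ if $\ell\notin U$. If $\ell\in U$, then either $V$ meets $\partial U$ and properly contains $U'$, or $V$ is a third component of $\E-\partial U$ and is fixed. So swaps give replacements.

Let $\Theta$ be maximal and $m\notin\Theta$. There is a \emph{witness} for $m$: a pair of distinct sectors $U\sim U'$ with $m\in U'$ and $U$ meeting $\Theta$. By Lemma~\ref{ball} we can take $U'$ maximal. We show, by downward induction on $\omega=\partial U$, that $U$ is then a sector of $\Theta$.

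Take $\ell\in\lk(\omega)-(U\cup U')$. If $\omega$ is free, take $\ell$ to be a free line with link $\omega$ that is not equivalent to $U$. If $\ell\in\Theta$ we are done. Otherwise let $V\sim V'\ni\ell$ be a maximal witness for $\ell$, with $V'=U(n,\ell)$. Since $n\notin\omega$, one of $U,U'$ misses $\st(n)$. If $V'$ met $\omega$ it would properly contain that one. This is impossible, because $V'$ misses $\Theta$ and $U'$ is maximal. So $\omega\subset\partial V$.

If $\omega$ is free then $V'=\{\ell\}$, so $V$ is a line of $\Theta$ in $\lk(\omega)-U$, as required. Otherwise $\partial V\supsetneq\omega$, and by induction $V$ is a sector of $\Theta$. Swapping $V'$ with $V$ fixes $\omega$, $U$, and $U'$. Replace $\ell$ by its image and repeat. Applying the inverse maps to $\Theta$ instead gives a sequence of replacements as in Lemma~\ref{walk}, so we reach $\Theta$. Thus $\Theta$ is a chamber.

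Now fix a chamber $\Theta_0$. If $U$ is a sector of $\Theta_0$ and $\sigma$ swaps it with $U'$, the \emph{fold} is $\sigma$ on $U'$ and is trivial elsewhere. It fixes $\Theta_0$, and on any transversal it agrees with $\sigma$ or with $1$. By Lemma~\ref{walk}, finitely many folds carry any given finite set into $\Theta_0$.

It remains to see that a fold keeps equivalent sectors $V_1,V_2$ of chambers $\Theta_1,\Theta_2$ equivalent. The only case to check is that $\Theta_1$ meets $U'$ and $\Theta_2$ meets $U$, where we need $\sigma V_1\sim V_2$. This is clear if $\partial V_1$ misses $U\cup U'$. Suppose it meets $U'$, and write $V_2=U(\ell,m)$ with $\ell\in\Theta_2$. Then $\ell\in\partial U$, and $V_2$ lies in neither $U$ nor $U'$. So $\sigma V_2=V_2$, which suffices. If $\partial V_1$ meets $U$ then, symmetrically, $\sigma V_1=V_1$.
\end{proof}

\subsection{Facing sectors}
In $W'$, a region that crosses the wall of a generator crosses that of its twin. So a flat sector has trivial stabilizer in $W'_E$. For a flat class $\tau$, the density $w'(\tau)$ is therefore the number of its members whose footprint contains a given vertex of the region of their boundary. This is also the number of $W'$--types in $\tau$.

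\begin{lemma}\label{corner}
Some chamber has no two facing flat sectors whose classes both have $w'>1$.
\end{lemma}
\begin{proof}
We work in $W'$. First observe that if $U$ and $V$ are flat, and $\partial V$ meets $U$ and lies in $U\cup\partial U$, then every sector parallel to $V$ either lies properly in $U$ or contains $K(U)$. The hypothesis holds if $V\subsetneq U$. It also holds if $K(V)$ meets $U$, since $K(V)$ is a clique.

The \emph{size} of a flat sector $U$ is the number of flat sectors contained in $U$ whose footprints contain a given vertex of the footprint of $U$. It is finite and depends only on the type. If $V\subsetneq U$ and their footprints meet, then $V$ has smaller size. The \emph{cost} of a flat sector is the least size in its class. A flat sector is \emph{heavy} if its size exceeds its cost.

Choose a chamber $\Theta$ for which the decreasingly ordered list of costs of its heavy sectors is lexicographically least. Suppose it has a heavy sector $U$, and replace $U$ by an equivalent $U'$ of least size. By Lemma~\ref{move} we may assume the new chamber lies in $T'(\{1\})$. By Lemma~\ref{ball}, the footprints of its flat sectors contain $1$. If $V$ is a new heavy sector, then two members of its class have footprints containing $1$. By \eqref{repl} and the observation, one of them lies properly in $U'$. So $V$ costs less than $U$, a contradiction.

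So $\Theta$ has no heavy sectors, and we may assume $\Theta\subset T'(\{1\})$. Suppose its sectors $U,V$ face each other and have $w'>1$. Take other members $U',V'$ of their classes with footprints containing $1$. By the observation, $U'\subsetneq V$ and $V'\subsetneq U$. Writing $s$ for size, $s(U)\le s(U')<s(V)\le s(V')<s(U)$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Sufficiency is Proposition~\ref{suff}, and (LS) is necessary by Theorem~\ref{ls}. Let $\Theta_0$ be given by Lemma~\ref{corner}.

As $\lambda$ varies, the values of $\log w^\lambda$ on the classes of the flat sectors of $\Theta_0$ form an affine space. By Lemma~\ref{balanced}, the stabilizer of $\Theta_0$ in $\G$ acts on it by permuting coordinates. Let $\lambda_0$ give a fixed point. If a flat class $\tau$ contains a sector of a chamber $\Theta$, take $g\in\G$ with $g\Theta=\Theta_0$, and color $\tau$ by $\bar w(\tau)=w^{\lambda_0}(g\tau)$. This does not depend on $g$. By Lemma~\ref{fold} it does not depend on $\Theta$. Give all remaining classes one further color. The coloring is $\G$--invariant.

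By Lemmas~\ref{move} and~\ref{fold}, Proposition~\ref{recog} applies. It gives (EG) with $\Delta=\Theta_0$, and with a color preserving label map $q$.

Choose finitely many chambers whose sectors represent all flat classes at separators whose $W$--regions contain $1$. Label them as in Lemma~\ref{fold} and pull back $\lambda_0$. This gives a scale $\lambda_1$ with $w^{\lambda_1}=\bar w$ on these classes. Each $W$--orbit of rigid lines has exactly one member whose region contains $1$. So we can make $\lambda_1$ invariant under $W$, and then $w^{\lambda_1}=\bar w$ everywhere.

Set $\lambda=\lambda_1\cdot(\lambda'/\lambda_0)\circ q$. It takes finitely many values, and $w^\lambda(\tau)=w'(q\tau)$. So (D) holds with $\mu=w'$.
\end{proof}

\section{The algorithm}\label{sec:algo}
Condition (LS) can be checked by inspection, so assume it holds.

\subsection{Computing in the graph of lines}
\begin{lemma}\label{regular}
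One can list the types of sectors and compute their stabilizers. One can decide membership in and inclusion of sectors, whether a finite set of lines is convex, and whether it is a chamber for a given admissible relation.
\end{lemma}
\begin{proof}
We ignore indices, which cause no difficulty. Call a set of lines \emph{regular} if, for each active $L\subset\Gamma$, the reduced words $w$ with $wW_Lw^{-1}$ in the set form a regular language. Regular sets are effectively closed under Boolean operations and translation, and emptiness is decidable.

Note that a finite automaton can mark the letters of a reduced word that form its gate in a special subgroup $W_T$. They are the letters in $T$ that commute with all earlier unmarked letters. So by (F2), for a standard coset $P$ and a set $S$, it is a regular condition on $u$ that $uW_S$ be coarsely contained in $P$. Hence $\omega_P$ and the set of isolated vertices of $\E-\omega_P$ are regular.

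Let $n$ be a nonisolated vertex, translated so that $1\in P_n$. By Lemma~\ref{conn}, a nonisolated line $wW_Lw^{-1}$ is outside the component of $n$ exactly when $w=uv$ and some cut $uW_S$, coarsely contained in $P$, has the two regions on opposite sides. The sides are determined by the last letter of $u$ and the first letter of $v$ outside $S$, or by the regions themselves if there are no such letters. So every component is regular.

Now let $F$ be essential and loose, with a line in each factor, and let $E=\lk(F)$. By Lemmas~\ref{conn} and~\ref{sectors}(1), a large component of $\E-\omega_{W_F}$ is full unless it is separated from a line of $W_E$ by a cut whose essential part has a group properly contained in $W_F$. So the union of the large full components is regular. If $U$ is one whose footprint contains $1$, then $wW_Lw^{-1}\in W_EU$ exactly when deleting the gate of $w$ in $W_{F\cup E}$ gives a line of $U$. So $W_EU$ is regular.

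We can therefore list the orbits one at a time, until nothing remains. The stabilizer of $U$ is generated by the generators preserving it. By Lemma~\ref{ball} we can list the separators of a finite set. The remaining questions are then inclusions between regular sets.
\end{proof}

\begin{lemma}\label{slide}
Let $T_0\subset T$ be convex. Suppose each pair in $T$ has at most $c$ separators, and $T$ meets at most $c$ full components of each separator. Then shuffles fixing $T_0$ pointwise, followed by an element of $W$ if $T_0=\emptyset$, move $T$ into a finite set computable from $\Gamma$, $c$, and $T_0$.
\end{lemma}
\begin{proof}
Mark the lines of $T_0$ by their fibers nearest to $1$, and the other lines of $T$ arbitrarily. Give lines with the same subgroup the same mark. Shuffles will carry marks along.

Treat the separators $\omega$ of $T$ by decreasing $|F|$. By induction and Lemma~\ref{small}, each large full component $U$ meeting $T$ has a fiber of $\omega$ in its footprint at computably bounded distance from the marks of $T\cap\lk(\omega)\cap U$. For a component that is a single line, use its mark. If several of these components meet $T_0$, then $\omega$ is a separator of $T_0$, and convexity of $T_0$ puts their fibers at computably bounded distance from $1$.

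Shuffle the large components that miss $T_0$, and re-mark the single lines whose subgroups do not occur in $T_0$, so that all these fibers are close together. This needs only a computable radius, as there are at most $c$ components and each orbit of sectors is infinite. Now the marking is coherent at $\omega$. An earlier separator has a line outside $\omega$, on whose star the shuffle acts by one element of $W$. So coherence there is preserved. At the end apply Lemma~\ref{small} and permute indices.
\end{proof}

A convex set $T$ satisfies the hypotheses with $c=2|T|$, since each separator of a pair $\{m,m'\}$ is $\partial U(\ell,m)$ or $\partial U(\ell,m')$ for some $\ell\in T$.

\begin{lemma}\label{bound}
One can compute $N$ such that, if $\Gamma$ is RAAGedy, the chambers of Section~\ref{sec:nec} are convex and have size at most $N$.
\end{lemma}
\begin{proof}
All chambers are $\G$--translates of one set $\Lambda(y)$ from Proposition~\ref{recog}, so they are convex. Let $N_0$ be the number of types. A chamber $\Theta$ meets at most $N_0+1$ full components of a separator. By Lemma~\ref{fold}, for a sector $U$ of $\Theta$ the number $|U\cap\Theta|$ depends only on the type of $U$. Sectors of $\Theta$ correspond to its blocks, so properly nested sectors of $\Theta$ have distinct types.

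Order the separators of a pair $m,m'\in\Theta$ by inclusion of the component of $m$, which reverses inclusion of the component of $m'$. By convexity, one of the two components is a sector of $\Theta$. So chains have length at most $2N_0$. If $\omega,\omega'$ are incomparable then $\omega'$ meets both components of $\omega$, so $\lk(\omega')\subset\omega$. Hence an antichain gives a clique, and has at most $\delta$ members. So Lemma~\ref{slide} applies with $c=2\delta N_0+1$.
\end{proof}

\subsection{The decision procedure}
\begin{proof}[Proof of Theorem~\ref{algo}]
Run through the finitely many admissible relations, and the finitely many $W$--invariant colorings of their flat classes, up to renaming colors. Give the other classes one further color. Let $\C$ be the family of convex chambers of size at most $N$. Accept if, for some choice, the following hold.
\begin{enumerate}
\item $\C$ is nonempty. Fix $\Theta_0\in\C$.
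\item For each $\Theta\in\C$, each sector $U$ of $\Theta$, and each type in the class of $U$, some convex set of size at most $2N$ contains both $\Theta$ and a member of $\C$ that replaces $U$ by a sector of that type.
\item Condition (b) of Proposition~\ref{recog} holds, with color preserving labellings.
\item For some $W$--invariant scale $\lambda_1$, the function $w^{\lambda_1}$ is constant on each color of flat classes.
\item For some scale $\lambda_2$, the values $\mu$ of $w^{\lambda_2}$ on the classes of the flat sectors of $\Theta_0$ are positive integers, and no two of these sectors with $\mu>1$ face each other.
\end{enumerate}

Conditions (1)--(3) are invariant under $W$ and under shuffles. By Lemma~\ref{slide}, their quantifiers can be restricted to computable finite sets, so they are decidable by Lemma~\ref{regular}. After taking logarithms, (4) is a linear system with integer coefficients whose constants are logarithms of rationals. It can be solved one prime at a time.

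For (5), run through the possible sets on which $\mu$ may exceed 1. We need $\log\mu-\log w$ to lie in the column space of a matrix of zeros and ones. Equivalently, for each prime $p$ the difference of the $p$--adic valuations lies in that space. This is an integer linear program in the nonnegative valuations of $\mu$, and only the primes occurring in $w$ matter.

Suppose the algorithm accepts. Shuffles fixing $\Theta$ act transitively on the sectors of a given type that are equivalent to $U$ and different from it. So (2) gives (a) of Proposition~\ref{recog}, and we get (EG), with a color preserving label map $q$. The scale $\lambda_1\cdot(\lambda_2/\lambda_1)\circ q$ gives (D). By Theorem~\ref{main}, $\Gamma$ is RAAGedy, and we output the graph of Lemma~\ref{repeat}.

Conversely, suppose $\Gamma$ is RAAGedy. Take the relation of Section~\ref{sec:nec} and the coloring $\bar w$. By Lemma~\ref{bound}, $\C$ consists of all chambers. Conditions (1), (3), and (4) were established there. So was (5) for one chamber, and hence for all, by Lemma~\ref{balanced}.

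For (2), apply an element of $\G$ so that $\Theta=\Lambda(y)$, and write $U=U(\ell,m)$. Let $y'$ be adjacent to $y$ in the direction $\ell$. After a swap fixing $\Theta$, we may assume that the new sector $U'$ is the one chosen by $y'$. Exchanging $U$ and $U'$ by the element of $A_{\Theta_0}$ that takes $y$ to $y'$ preserves $\sim$. As in Lemma~\ref{fold} it gives a replacement, and this lies in the convex set $\Lambda(y)\cup\Lambda(y')$.
\end{proof}

\section{Further questions}
We have not implemented the algorithm, and the bounds in Section~\ref{sec:algo} are far from practical. Our constructions also give no information about commensurability.

\begin{question}
What is the complexity of deciding whether a graph is RAAGedy?
\end{question}

\begin{question}
Is there an analogue of Theorem~\ref{main} for Coxeter groups that are not right-angled?
\end{question}

\end{document}
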